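# Sharp parametric isoperimetry and the widths of integral cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Guth–Liokumovich conjecture that the Federer–Fleming isoperimetric inequality holds for continuous families of cycles, with a constant independent of the number of parameters. Up to an arbitrarily small error we obtain Almgren's optimal constant. We also show that the min-max volumes of cup powers in the space of *integral* $k$-cycles grow like $p^{(n-k)/n}$ in every codimension at least two, and we deduce a Weyl law on Euclidean domains.

## 1. Results

A *family* is a flat-continuous map from a finite complex $X$ to a space of flat chains. A *filling* of a family of cycles $F$ is a family $H$ with $\partial H(x)=F(x)$ for all $x$. We write $\mathbf M$ for mass and $\mathcal F$ for the flat norm. Throughout, $1\le k<n$ and
$$m=n-k,\qquad \beta=\frac{k+1}{k},\qquad \gamma=\frac{\operatorname{Vol}(B^{k+1})}{\operatorname{Vol}(S^k)^{\beta}}.$$

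### The parametric isoperimetric inequality

Federer and Fleming [FF] proved that an integral $k$-cycle $T$ in $\mathbb R^n$ bounds a chain of mass at most $c(n)\mathbf M(T)^\beta$. Almgren [A2] proved that the optimal constant is $\gamma$.

Guth and Liokumovich [GL, Conjecture 1.4] conjectured that every family of cycles has a filling with $\mathbf M(H(x))\le c(n)\mathbf M(F(x))^\beta$. They noted that even a constant subexponential in $\dim X$ would be of interest, and asked whether $c(n)$ can be replaced by $c(k)$. The closest result I know is qualitative. Staffa [S, §3] showed that sufficiently small families have small fillings, with a threshold depending on $\dim X$.

**Theorem 1.** *Let $G=\mathbb Z$ or $\mathbb Z/q$, and let $F:X\to\mathcal Z_k(\mathbb R^n;G)$ be any family.*

*(a) For every $\varepsilon>0$ there is a filling with $\mathbf M(H(x))\le(\gamma+\varepsilon)\,\mathbf M(F(x))^\beta+\varepsilon$ for all $x$.*

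*(b) There is a filling with $\mathbf M(H(x))\le 4\gamma\,\mathbf M(F(x))^\beta$ for all $x$.*

Part (b) proves the conjecture with a constant depending only on $k$. Round spheres show that $\gamma$ in (a) is optimal. No bound on masses, supports or mass concentration is assumed.

### Widths of integral cycles

Let $M^n$ be a compact connected oriented Riemannian manifold, or a bounded Lipschitz domain in $\mathbb R^n$. Let $\mathcal Z_k(M)$ be its space of integral cycles relative to $\partial M$.

By [A1], $\mathcal Z_k([0,1]^n)$ is weakly a $K(\mathbb Z,m)$, and $\pi_m$ is generated by a family of parallel planes. Restricting cycles to an oriented embedded cube therefore defines a class $\lambda\in H^m(\mathcal Z_k(M);\mathbb Z)$. It is independent of the cube and compatible with restriction to subdomains. For $m\ge2$, put
$$\mathbb V_p(M)=\inf\Big\{\sup_{X}\mathbf M(F):\ (F^*\lambda)^p\neq0\Big\}.$$

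We also use the Čech version $\omega_p(M)\le\mathbb V_p(M)$. It is the infimum of $\sup_Y\mathbf M(F)$ over families $F$ of bounded mass and closed sets $Y\subset X$ such that $(F^*\lambda)^p$ is nonzero on every neighbourhood of $Y$.

For mod 2 cycles, Gromov [Gr] and Guth [Gu] proved that the widths have order $p^{m/n}$. The mod 2 Weyl law is now known in all dimensions [LMN, GL, S, W].

For integral cycles, Guth [Gu, Appendix 2] left the order of growth open, because his upper bound relies on cancellation mod 2. Parallel planes give $O(p)$. Complex hypersurfaces give the expected order when $m=2$ and $n$ is even. Shibata [Sh] recently proved a Weyl law for an Abelian–Higgs analogue on domains in $\mathbb R^4$, and records the Weyl law for integral cycles of codimension two as open in general.

**Theorem 2.** *Let $m\ge2$ and $d\ge d_0(M)$. If $\dim X\le d$, every $u\in H^m(X;\mathbb Z)$ equals $F^*\lambda$ for some family $F:X\to\mathcal Z_k(M)$ with*
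$$\mathbf M(F(x))\le C(n)\operatorname{Vol}(M)^{k/n}d^{m/n}.$$
*Moreover, for all large $p$,*
$$c(n)\operatorname{Vol}(M)^{k/n}p^{m/n}\le\omega_p(M)\le\mathbb V_p(M)\le C'(n)\operatorname{Vol}(M)^{k/n}p^{m/n}.$$

**Theorem 3.** *For $m\ge2$ there is $a(n,k)\in(0,\infty)$ such that every bounded Lipschitz domain $U\subset\mathbb R^n$ satisfies*
$$\lim_{p\to\infty}p^{-m/n}\omega_p(U)=a(n,k)\operatorname{Vol}(U)^{k/n}.$$

Theorem 3 is proved for $\omega_p$, and I do not claim that $\omega_p=\mathbb V_p$. The integral Weyl law on general manifolds is not settled here.

### Method

Theorem 1 starts from the localization idea of Guth–Liokumovich and Staffa [GL, §2; S, §3]. One interpolates between flat-close cycles one small cell at a time, always switching to the cycle with the least mass in that cell.

We alternate this interpolation with isotopies whose swept volume is paid for by the loss of mass. Almgren's mean curvature inequality, together with a form of Pitts's replacement and combinatorial arguments [P], shows that each round makes definite progress.

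Theorem 2 uses Guth's bend-and-cancel construction, which also underlies [S, §4]. We replace cancellation mod 2 by a continuous rounding of real chains.

## 2. Conventions and quoted facts

Flat chains are elements of the flat completion of the polyhedral chains. We use slicing, the homotopy formula and the following facts [F, Fl].

* A chain of finite mass is rectifiable, with density at least 1 almost everywhere.
* Cycles of bounded mass in a compact manifold form a flat-compact set.
* If $T_i\to T$ in the flat norm, $\|T_i\|\le\nu_i$ and $\nu_i\to\nu$ weakly, then $\|T\|\le\nu$.
* In $\mathbb R^n$ or a flat torus, a boundary $T$ of small flat norm bounds a chain of mass $O(\mathcal F(T))$.

In particular, $\operatorname{Fill}(T)=\inf\{\mathbf M(S):\partial S=T\}$ is finite and continuous on $\mathcal Z_k(\mathbb R^n;G)$.

For a $k$-varifold $V$, let $\|V\|$ be its weight measure, $|V|$ its total mass and $\Theta(V,z)$ its upper density. The varifold of a chain $T$ is $\mathbf v(T)$. For smooth $f$, the area formula gives $\mathbf v(f_\#T)\le f_\#\mathbf v(T)$. Put $\alpha_k=\operatorname{Vol}(B^k)$.

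We need two facts about varifolds whose first variation is bounded by $h\|V\|$.

**(Mon)** [All, §5] The function $e^{ht}t^{-k}\|V\|(B(z,t))$ is nondecreasing in $t$. Hence the density exists, is finite, and is upper semicontinuous.

**(Alm)** [A2; Sa] If such a varifold is nonzero and has compact support in $\mathbb R^n$, then $\mathcal H^k(\operatorname{spt}\|V\|)\ge(k/h)^k\operatorname{Vol}(S^k)$.

Let $\mu_t$ be the pushforward by $y\mapsto ty$, for $t\in[0,1]$. It is jointly continuous in $t$ and the chain. It increases neither $\mathbf M$ nor $\operatorname{Fill}$, and $\mu_0=0$ in positive dimensions.

**Lemma 4.** *If $\dim X\le d$ and $F:X\to\mathcal Z_k(\mathbb R^n;G)$ satisfies $\operatorname{Fill}(F(x))<\eta$ for all $x$, then $F$ has a filling of mass at most $(4d+2)\eta$.*

*Proof.* Triangulate $X$ so that $\operatorname{Fill}(F(x)-F(x'))\le\alpha:=\eta/(4d+1)$ on each simplex. At each vertex $v$ choose $H(v)$ with boundary $F(v)$ and mass less than $\eta$.

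Proceed by skeleta. Regard a simplex $\Delta$ as the cone over $\partial\Delta$, choose a vertex $v$ of $\Delta$, and set
$$H(x,t)=H(v)+\mu_t\big(H(x)-H(v)\big),\qquad x\in\partial\Delta.$$
By induction, $\mathbf M(H)\le(2j+1)\eta$ and $\operatorname{Fill}(F-\partial H)\le2j\alpha$ on the $j$-skeleton.

Thus $\operatorname{Fill}(F-\partial H)<\eta/2$ on $X$. Repeat with $F-\partial H$ in place of $F$. The resulting series converges uniformly in mass, and its sum is the required filling. ∎

### Setting for §§3–5

Every finite complex is homeomorphic to a union of faces of some cube $[0,1]^l$. Fix $l$ and $d$. A *parameter space* is a subcomplex, of dimension at most $d$, of a dyadic subdivision of $[0,1]^l$. Barycentric subdivision of finer dyadic grids gives it arbitrarily fine triangulations in which each vertex has at most $D=D(l)$ neighbours. We use only such triangulations.

Fix $A>0$ and $0<\varepsilon<\min(A/2,1/4)$. We work in the torus $\mathbb T=\mathbb R^n/L\mathbb Z^n$, where
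$$L>1+4e\,\varepsilon^{1-k}(A+1)/\alpha_k.\tag{1}$$
Constants may depend on all these data, but not on the parameter space or the family.

For a $k$-cycle $T$ in $\mathbb T$ define
$$b_\delta(T)=\inf\{\mathbf M(S):\ \partial S=0,\ \mathcal F(S-T)<\delta\}.$$
This is nonincreasing in $\delta$ and at most $\mathbf M(T)$.

## 3. Interpolation

**Lemma 5.** *For every $\eta\in(0,1)$ there is $\delta>0$ with the following property. Let $F$ be a family of $k$-cycles in $\mathbb T$, on a parameter space, with $b_\delta(F(x))\le A$. Then there are a family of chains $C(x)$ and a weakly continuous family of varifolds $V(x)$ such that*
$$\mathbf v(C(x))\le V(x),\qquad |V(x)|\le b_\delta(F(x))+\eta,\qquad\mathcal F(C(x)-F(x))\le\eta.$$

*Proof.* We choose small constants $\alpha,\rho,\delta$ in this order, with $(1+\alpha)^d\le2$.

*Collapsing maps.* For small $r_0>0$ there is a smooth function $g:[0,\infty)\to[0,1]$ with $g=0$ on $[0,r_0]$, $g=1$ on $[\alpha,\infty)$ and $0\le tg'(t)\le\alpha$. For $z\in\mathbb T$ and $s\in[0,1]$ put
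$$c_{z,s}(y)=z+\big(1-s+s\,g(|y-z|)\big)(y-z),$$
extended by the identity outside $B(z,\alpha)$. This map is $(1+\alpha)$-Lipschitz and moves points by at most $\alpha$. Also $c_{z,0}$ is the identity, and $c_{z,1}$ is constant on $B(z,r_0)$. Choose $\rho$ with $L/\rho\in\mathbb N$ and $2\sqrt n\rho<r_0$.

*Vertices.* Triangulate so that $\mathcal F(F(x)-F(x'))<\delta$ on each simplex. For each vertex $v$ choose a cycle $T_v$ with $\mathcal F(T_v-F(v))<2\delta$ and $\mathbf M(T_v)\le b_{2\delta}(F(v))+\alpha$. Whenever $x$ and $v$ lie in a common simplex,
$$\mathbf M(T_v)\le b_\delta(F(x))+\alpha.\tag{2}$$
For each edge $uw$ write $T_u-T_w=R_{uw}+\partial S_{uw}$, with $\mathbf M(R_{uw})+\mathbf M(S_{uw})<5\delta$.

*Grids.* Give each vertex $v$ a generic translate of the cubical grid of side $\rho$, whose walls carry no mass of any of these chains. At most $(D+1)^2$ edges $uw$ lie in a simplex containing $v$. By averaging over translates, we can arrange that the slices of the corresponding $S_{uw}$ by the walls have total mass $O(\delta/\rho)$.

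The *cells* of a simplex $\Delta$ are the open cells of the common refinement of the grids of its vertices. A *$\Delta$-labelling* is a function $\ell$ that is constant on each of these cells and takes values in the vertices of $\Delta$. A labelling for a face of $\Delta$ is also a $\Delta$-labelling. Put
$$T[\ell]=\sum_uT_u\llcorner\{\ell=u\}.$$
For a vertex $w$ of $\Delta$ we have $T[\ell]-T_w=\sum_{u\ne w}(R_{uw}+\partial S_{uw})\llcorner\{\ell=u\}$. Restriction commutes with $\partial$ up to the slices just estimated. Hence
$$\mathcal F(T[\ell]-T_w)=O(\delta/\rho).\tag{3}$$

*Induction over skeleta.* For $x$ in a simplex $\Delta$ of dimension $j$, we construct a $\Delta$-labelling $\ell_x$ and a smooth map $\chi_x:\mathbb T\to\mathbb T$ with these properties:

1. $\mathbf M(T[\ell_x])\le\max_{v\in\Delta}\mathbf M(T_v)$.
2. $\chi_x$ is $(1+\alpha)^j$-Lipschitz, moves points by at most $j\alpha$, and depends continuously on $x$ in $C^1$.
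3. For each $x_0$ and all $x$ near $x_0$, the derivative of $\chi_x$ vanishes on $\{\ell_x\ne\ell_{x_0}\}$.

At a vertex $v$ take $\ell_v\equiv v$ and $\chi_v=\mathrm{id}$. Suppose the data are given on $\partial\Delta$. We deform them to data independent of $x$, which extends them over the cone $\Delta$.

Treat the cells $Z$ of $\Delta$ one after another. Fix $y\in Z$, and choose a vertex $w$ of $\Delta$ minimizing $\|T_w\|(Z)$. Perform three moves:

* Deform $\chi_x$ through $c_{\chi_x(y),s}\circ\chi_x$, with $s$ going from 0 to 1. At $s=1$ this map is constant on $Z$, because $2\sqrt n\rho<r_0$.
* Keep $s=1$ for an interval of time. In the middle of this interval, change the label on $Z$ to $w$.
* Return $s$ to 0.

Changing the label does not increase $\mathbf M(T[\ell_x])$, so property 1 persists. Property 2 holds because only one additional collapsing map is present at any time. Property 3 follows from the chain rule, and from the fact that $Z$ is collapsed when its label changes.

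After all cells have been treated, the labelling is independent of $x$. Finish by deforming $\chi_x$ linearly to the identity. This completes the induction.

*Conclusion.* Set $C(x)=\chi_{x\#}T[\ell_x]$ and $V(x)=\chi_{x\#}\mathbf v(T[\ell_x])$. By property 3, we may replace $\ell_x$ by $\ell_{x_0}$ in both formulas when $x$ is near $x_0$. Both families are therefore continuous.

By (2), $|V(x)|\le(1+\alpha)^{kd}(b_\delta(F(x))+\alpha)$. By (3) and the homotopy formula applied to $T_w$,
$$\mathcal F(C(x)-F(x))=O(\delta/\rho+\alpha).$$
Taking $\alpha$ small, and then $\delta$ small, proves the lemma. ∎

## 4. Critical varifolds

For $\kappa>0$, a varifold $V$ and a smooth vector field $\xi$, put
$$E_\kappa(V,\xi)=\int\big(\kappa\operatorname{div}_S\xi+|\xi^{\perp}|\big)\,dV(z,S),$$
where $\xi^\perp$ is the component normal to $S$. This is continuous in $V$ and convex in $\xi$.

Call $V$ *$\kappa$-critical* in an open set $B$ if $E_\kappa(V,\xi)\ge0$ for all $\xi$ compactly supported in $B$. In that case the first variation of $V$ in $B$ is bounded by $\kappa^{-1}\|V\|$. Criticality is a local property, because $E_\kappa(V,\xi)=\sum_iE_\kappa(V,f_i\xi)$ for every partition of unity $(f_i)$.

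For an isotopy $\phi_t$ with velocity field $\xi_t$, define the swept volume
$$\operatorname{Sw}_t(\phi,V)=\int_0^t\!\!\int|\xi_s^\perp|\,d(\phi_{s\#}V)\,ds.$$
If $\mathbf v(C)\le V$, the area formula gives
$$\mathbf M\big(\phi_\#([0,t]\times C)\big)\le\operatorname{Sw}_t(\phi,V).\tag{4}$$

The isotopy is *$\kappa$-admissible* for $V$ if $\operatorname{Sw}_t(\phi,V)\le\kappa(|V|-|\phi_{t\#}V|)$ for all $t$. We allow isotopies that are piecewise smooth in time, so admissible isotopies can be concatenated. Flowing briefly along a field with $E_\kappa<0$ gives the following observation.

**(O)** If $W$ is not $\kappa$-critical in $B$, there is $c>0$ such that every varifold near $W$ loses mass at least $c$ under some $\kappa$-admissible isotopy supported in $B$.

Let $\mathcal A_\kappa(V,B)$ be the closure of the set of endpoints $\phi_{1\#}V$ of $\kappa$-admissible isotopies supported in $B$. It is compact. Define
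$$\operatorname{def}(W,B)=\|W\|\big(\{z\in B:\Theta(W,z)<1\}\big),$$
$$\operatorname{gain}_\kappa(V,B)=\sup_{W\in\mathcal A_\kappa(V,B)}\big(|V|-|W|+\operatorname{def}(W,B)\big).$$

The next lemma says that mass of density less than one can be discarded.

**Lemma 6.** *Given a varifold $W$, an open set $B$ (possibly empty) and $\theta>0$, there are an open neighbourhood $\mathcal U$ of $W$ and $\zeta>0$ with the following property. Suppose $|V'|\le A+2$ and $V'$ agrees over $B$ with a member of $\mathcal U$. Suppose also that $\|C'\|\le\|V'\|$ and that $T'$ is a cycle with $\mathcal F(T'-C')<\zeta$. Then*
$$b_\theta(T')\le|V'|-\operatorname{def}(W,B)+\theta.$$

*Proof.* Otherwise take counterexamples $V_i',C_i',T_i'$ with shrinking $\mathcal U$ and $\zeta$. Since $\mathcal F(\partial C_i')\to0$, the chains $C_i'$ differ from cycles by chains whose mass tends to zero.

Along a subsequence, $C_i'$ and $T_i'$ therefore converge to a cycle $T$, and $V_i'\to V'$. We have $\|T\|\le\|V'\|$, and $V'=W$ over $B$. As $T$ has density at least 1 almost everywhere, $\mathbf M(T)\le|V'|-\operatorname{def}(W,B)$. But $b_\theta(T_i')\le\mathbf M(T)$ for large $i$, a contradiction. ∎

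**Lemma 7.** *Let $V$ be $\kappa$-critical in $\mathbb T$, and let $y\in\operatorname{spt}\|V\|$ satisfy $\Theta(V,y)<1$. Then for all small $r$,*
$$\liminf_{V'\to V}\operatorname{gain}_\kappa(V',B(y,2r))>0,$$
*where $V'=V$ is allowed.*

*Proof.* First choose $s$ small, and then take any sufficiently small $r<k\kappa$, so that
$$e^{s/\kappa}\|V\|(\overline B(y,s+r))<\alpha_ks^k.\tag{5}$$
Put $B=B(y,2r)$ and $\Omega=B(y,r)\setminus\overline B(y,r/2)$.

Suppose $V_i\to V$ and $\operatorname{gain}_\kappa(V_i,B)\to0$. Let $W_i$ minimize mass in $\mathcal A_\kappa(V_i,\Omega)\subset\mathcal A_\kappa(V_i,B)$. By (O), $W_i$ is $\kappa$-critical in $\Omega$. Pass to a subsequential limit $W$. Then $|W|=|V|$, the varifolds $W$ and $V$ agree off $\overline\Omega$, and $\operatorname{def}(W_i,B)\to0$.

The varifold $W$ is $\kappa$-critical in $B$. Otherwise (O), applied to admissible endpoints close to $W_i$, would bound the gains from below. It is also $\kappa$-critical off $\overline\Omega$, and hence on all of $\mathbb T$.

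The measures $\|W\|$ and $\|V\|$ give the same mass to $\overline B(y,s+r)$. So (5) and (Mon) imply that $\Theta(W,z)<1$ for every $z\in\Omega$.

Suppose $z\in\Omega\cap\operatorname{spt}\|W\|$. Since $\operatorname{def}(W_i,B)\to0$, there are points $z_i\to z$ with $\Theta(W_i,z_i)\ge1$. Applying (Mon) to $W_i$ in $\Omega$ and passing to the limit gives $\Theta(W,z)\ge1$, which is impossible. Thus $\|W\|(\Omega)=0$.

Now test the criticality of $W$ with the field $\xi(z)=y-z$, cut off inside $\Omega$. This gives
$$(r/2-k\kappa)\,\|W\|(\overline B(y,r/2))\ge0.$$
The first factor is negative. The second is positive, since $W=V$ near $y$. This contradiction proves the lemma. ∎

From now on put
$$\kappa(a)=\gamma\beta a^{1/k}+\varepsilon,\qquad\Phi(a)=\gamma a^\beta+2\varepsilon a,$$
so that $\Phi'=\kappa+\varepsilon$. The round $k$-sphere of volume $a$ has radius $k\gamma\beta a^{1/k}$, which is less than $k\kappa(a)$.

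Let $\mathcal V$ be the compact metrizable space of varifolds in $\mathbb T$ of mass at most $A+1$. Call $V\in\mathcal V$ *critical* if it is $\kappa(|V|)$-critical in $\mathbb T$. The critical varifolds form a closed set.

**Lemma 8.** *The support of a nonzero critical varifold $V$ contains infinitely many points of density less than 1.*

*Proof.* Suppose the density is at least 1 on the whole support. By (Mon), each $\varepsilon$-ball centred on the support has mass at least $e^{-1}\alpha_k\varepsilon^k$. So the support is covered by at most $e(A+1)/(\alpha_k\varepsilon^k)$ balls of radius $2\varepsilon$.

By (1), no coordinate projection of the support is onto. Hence $V$ lifts to a compactly supported varifold in $\mathbb R^n$. Then (Alm) gives
$$|V|\ge\mathcal H^k(\operatorname{spt}\|V\|)\ge\big(k\kappa(|V|)\big)^k\operatorname{Vol}(S^k)>|V|,$$
a contradiction.

So one point of density less than 1 exists in the support. By (Mon), the set $\{\Theta<1\}$ is open and $\|V\|$ has no atoms. There are therefore infinitely many such points. ∎

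## 5. One round of mass reduction

**Proposition 9.** *There is $\sigma>0$ such that for every $\theta>0$ there is $\delta\in(0,\theta]$ with the following property. Let $F$ be a family of $k$-cycles in $\mathbb T$, on a parameter space, with $b_\delta(F(x))\le A$. Then there is a family of $(k+1)$-chains $H$ such that, for every $x$, the numbers $b=b_\delta(F(x))$ and $b'=b_\theta(F(x)-\partial H(x))$ satisfy*
$$b'\le\max(b-\sigma,2\varepsilon),\qquad\mathbf M(H(x))+\Phi(b')\le\Phi(b)+\theta.$$

*Proof.* Since $b_\theta$ is monotone in $\theta$, it suffices to treat small $\theta$ and to allow an error $O(\theta)$ in the second inequality. Choose $\tau>0$ such that $|\kappa(a)-\kappa(a')|\le\varepsilon$ whenever $|a-a'|\le4\tau$. Steps 1 and 2 do not depend on $\theta$.

**Step 1: near the critical set.** Apply Lemmas 7 and 8 at each critical varifold of mass at least $\varepsilon$. These varifolds have no atoms and form a compact set. We obtain a compact neighbourhood $\mathcal K\subset\mathcal V$ of that set, and a number $\sigma_1>0$, such that each $V\in\mathcal K$ has:

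* a constant $\kappa_V\in[\varepsilon,\kappa(|V|+\tau)]$;
* $D+1$ balls of equal radius, whose mutual distances exceed their diameter, each satisfying
$$\|V\|(\overline B)<\frac{\tau}{d+1},\qquad\operatorname{gain}_{\kappa_V}(V,B)>\sigma_1.$$

**Step 2: away from the critical set.** The open set $\mathcal N=\operatorname{int}\mathcal K\cup\{|V|<\varepsilon\}$ contains every critical varifold. Choose an open neighbourhood $\mathcal N'$ of the critical set whose closure lies in $\mathcal N$.

By convexity and a finite partition of unity, there are fields $\xi_V$ with $E_{\kappa(|V|)}(V,\xi_V)<-1$, depending continuously on $V$ in a compact neighbourhood of $\mathcal V\setminus\mathcal N'$. Let $g:\mathcal V\to[0,1]$ be continuous, supported in the interior of that neighbourhood, and equal to 1 off $\mathcal N'$.

Flow $V$ along $\xi_V$ for time $sg(V)$. For a sufficiently small fixed $s>0$, compactness gives $\sigma_2>0$ such that this isotopy:

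* is $\kappa(|V|)$-admissible and lowers the mass by at most $\tau$;
* either lowers the mass by at least $\sigma_2$, or ends in $\mathcal N$.

Put $\sigma=\frac12\min(\sigma_1,\sigma_2)$.

**Step 3: a finite list of local isotopies.** Fix a small $\theta<\tau$. For each $V\in\mathcal K$ and each of its balls $B$, choose $W\in\mathcal A_{\kappa_V}(V,B)$ with
$$|W|-\operatorname{def}(W,B)<|V|-\sigma_1.\tag{6}$$
Take $\mathcal U$ and $\zeta$ from Lemma 6. Shrink $\mathcal U$ so that its members have mass within $\theta$ of $|W|$. Choose a $\kappa_V$-admissible isotopy $\psi$, supported in $B$, with $\psi_{1\#}V\in\mathcal U$.

There is an open neighbourhood $\mathcal O_V$ of $V$ whose members $V^*$ satisfy, for each of these $D+1$ choices,
$$\big||V^*|-|V|\big|<\theta,\qquad\|V^*\|(B)<\frac\tau{d+1},\qquad\psi_{1\#}V^*\in\mathcal U,$$
$$\operatorname{Sw}_t(\psi,V^*)\le\kappa_V\big(|V^*|-|\psi_{t\#}V^*|\big)+\theta\quad\text{for all }t.\tag{7}$$

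Keep finitely many sets $\mathcal O_V$ covering $\mathcal K$. Let $\zeta$ be the least of the associated constants, including the one Lemma 6 gives for $B=\emptyset$.

**Step 4: construction of $H$.** Apply Lemma 5 with a precision $\eta\le\theta$ to be fixed below. This gives $\delta$, chains $C(x)$ and varifolds $V_0(x)\in\mathcal V$. Let $V_1(x)$ be the result of applying Step 2 to $V_0(x)$.

Take a fine triangulation of the parameter space. Call a vertex *active* if its closed star meets $V_1^{-1}(\mathcal K)$. If the triangulation is fine enough, $V_1$ maps the star of each active vertex into one of the chosen sets $\mathcal O_V$. This gives the vertex $D+1$ candidate balls.

Choose one candidate $B_v$ for each active vertex, so that adjacent vertices receive disjoint balls. To do so, treat the vertices in order of increasing radius. Each of the at most $D$ earlier neighbours excludes at most one candidate. Let $\psi^v$ be the isotopy associated with $B_v$.

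Let $t_v(x)$ be the barycentric coordinates of $x$. Define an isotopy $\phi^x$ in two stages. First perform the isotopy of Step 2. Then run each $\psi^v$ up to time $\min(1,(d+1)t_v(x))$. At most $d+1$ of these local isotopies move anything, and their supports are disjoint.

Parametrized on $[0,1]$, the isotopies $\phi^x$ depend continuously on $x$. Their space-time Lipschitz constants are bounded independently of $F$ and $\eta$. Set
$$H(x)=-\phi^x_\#([0,1]\times C(x)),\qquad V_2(x)=\phi^x_{1\#}V_0(x).$$
Then $H$ is continuous. The homotopy formula gives
$$F-\partial H-\phi^x_{1\#}C=(F-C)-\phi^x_\#\big([0,1]\times\partial(C-F)\big).$$
Fix $\eta$ so small that the right side has flat norm less than $\zeta$.

**Step 5: estimates.** Fix $x$. The first stage lowers the mass by an amount in $[0,\tau]$. By (7), each local isotopy lowers it by an amount in $[-\theta/\varepsilon,\tau/(d+1)]$. Mass losses and swept volumes add over disjoint balls. Hence
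$$-O(\theta)\le|V_0|-|V_2|\le2\tau.$$
All the constants $\kappa_V$ in use are at most $\kappa(|V_0|+2\tau)$. By (4), (7) and the choice of $\tau$,
$$\mathbf M(H)\le\kappa(|V_0|+2\tau)\big(|V_0|-|V_2|\big)+O(\theta)\le\Phi(|V_0|)-\Phi(|V_2|)+O(\theta).$$
We have $|V_0|\le b+\theta$. Lemma 6 with $B=\emptyset$ gives $b'\le|V_2|+\theta$. This proves the second inequality of the proposition.

For the first inequality there are three cases.

* If $|V_1|\le|V_0|-\sigma_2$, then $b'\le b-\sigma_2+O(\theta)$.
* If $|V_1|<\varepsilon$, then $b'\le\varepsilon+O(\theta)$.
* If $V_1\in\mathcal K$, choose $v$ with $t_v(x)\ge1/(d+1)$. This vertex is active, and $\psi^v$ is run to completion. Let $W$ and $\mathcal U$ be its data from Step 3. Over $B_v$, the varifold $V_2$ agrees with $\psi^v_{1\#}V_1\in\mathcal U$. Also $|V_2|\le|W|+O(\theta)$. Lemma 6 and (6) give
$$b'\le|W|-\operatorname{def}(W,B_v)+O(\theta)\le b-\sigma_1+O(\theta).$$

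For small $\theta$, each case gives $b'\le\max(b-\sigma,2\varepsilon)$. ∎

**Corollary 10.** *There is $\delta_0>0$ such that every family $F$ on a parameter space with $b_{\delta_0}(F(x))\le A$ admits a family $H$ with*
$$\mathbf M(H(x))\le\Phi\big(b_{\delta_0}(F(x))\big)+\varepsilon,\qquad\mathcal F(F(x)-\partial H(x))\le3\varepsilon.$$

*Proof.* Put $J=\lceil A/\sigma\rceil$ and $\delta_J=\varepsilon/J$. For $j=J,\dots,1$, let $\delta_{j-1}$ be given by Proposition 9 with $\theta=\delta_j$. Apply the proposition $J$ times and add the resulting chains. The mass estimates telescope, and at the end $b_{\delta_J}(F-\partial H)\le2\varepsilon$. ∎

## 6. Proof of Theorem 1

Let $\dim X\le d$, let $\eta>\max_x\operatorname{Fill}(F(x))$, and let $\varepsilon_0\in(0,1)$. Put $\Gamma=(8d+5)/\varepsilon_0$. We claim that $F$ has a filling with
$$\mathbf M(H(x))\le(\gamma+\varepsilon_0)\min\{\mathbf M(F(x))^\beta,\Gamma\eta\}+\varepsilon_0\eta.\tag{8}$$
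Taking $\varepsilon_0$ small then proves (a).

*Proof of (8).* Realize $X$ as a parameter space. Put $A=(\Gamma\eta)^{1/\beta}$ and let $\varepsilon$ be small. Let $\pi$ be the nearest-point projection onto $Q=[-L/4,L/4]^n$.

As $L\to\infty$, the maps $\pi_\#$ converge to the identity uniformly on the compact set $F(X)$. Indeed, they do not increase the flat norm, and compactly supported chains are dense. Choose $L$ satisfying (1) and $\mathcal F(F-\pi_\#F)\le\varepsilon$. Regard $\pi_\#F$ as a family in $\mathbb T$.

The set $Y=\{\mathbf M(F)\le A\}$ is closed. Choose a parameter space $P\subset X$ that is a neighbourhood of $Y$, and is so small that every point of $F(P)$ is at flat distance less than $\delta_0$ from $F(Y)$. On $P$ we then have
$$b_{\delta_0}(\pi_\#F(x))\le\min\{\mathbf M(F(x)),A\}.$$

Apply Corollary 10 on $P$. Push the result forward by the coordinatewise folding map $\mathbb T\to Q$, which is 1-Lipschitz and fixes $Q$. The boundary of the resulting family differs from $F$ by at most $4\varepsilon$ in the flat norm. Fill this difference using Lemma 4. For small enough $\varepsilon$ we obtain a filling $H_1$ of $F|_P$ with
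$$\mathbf M(H_1(x))\le\gamma\min\{\mathbf M(F(x))^\beta,\Gamma\eta\}+\varepsilon_0\eta.$$

Lemma 4 also gives a filling $H_0$ on all of $X$, of mass at most $(4d+2)\eta$. Choose a continuous $t:X\to[0,1]$ that equals 1 on $Y$ and is supported in the interior of $P$. Put
$$H=H_0+\mu_{t}(H_1-H_0).$$
On $Y$ we have $H=H_1$. Off $Y$ we have $\mathbf M(H)\le\gamma\Gamma\eta+(8d+5)\eta=(\gamma+\varepsilon_0)\Gamma\eta$. This proves (8).

*Proof of (b).* Put $f(x)=\operatorname{Fill}(F(x))$. Part (a), applied to a single cycle, gives $f\le\gamma\mathbf M(F)^\beta$.

For each $j\in\mathbb Z$ choose a subpolyhedron $X_j$ with $\{f\le2^{j+1}\}\subset X_j\subset\{f<2^{j+2}\}$. Let $H^j$ be a filling on $X_j$ satisfying (8) with $\eta=2^{j+2}$. On $\{2^j\le f\le2^{j+1}\}$ define
$$H=H^j+\mu_t(H^{j+1}-H^j),\qquad t=2^{-j}f-1.$$
These definitions agree on overlaps, so they give a continuous filling on $\{f>0\}$. It satisfies
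$$\mathbf M(H)\le3(\gamma+\varepsilon_0)\min\{\mathbf M(F)^\beta,8\Gamma f\}+24\varepsilon_0f.$$
The right side tends to 0 with $f$, so $H$ extends continuously by zero to $\{f=0\}$. For small $\varepsilon_0$ the right side is at most $4\gamma\mathbf M(F)^\beta$. ∎

## 7. The upper bound in Theorem 2

Here $G=\mathbb Z$ and $m\ge2$, and $C$ denotes constants depending only on $n$.

We may assume that $M$ is closed. Otherwise embed it isometrically in a closed connected oriented manifold of volume at most $3\operatorname{Vol}(M)$, obtained by doubling a slight enlargement, and restrict the cycles.

For small $r$, the manifold has a triangulation $K$ whose simplices are $C$-bilipschitz to regular simplices of side $r$, with vertex degrees at most $C$ [B]. It has at most $C\operatorname{Vol}(M)r^{-n}$ simplices.

The following is a version of Guth's bending construction [Gu, §5].

**Lemma 11.** *There is a family $\varphi:S^m=\mathbb R^m\cup\{\infty\}\to\mathcal Z_k(M)$ with these properties: $\varphi(\infty)=0$; the class $\varphi^*\lambda$ is a generator; and each $\varphi(y)$ differs from a simplicial chain of $K$ by a chain of mass at most $Cr^k$.*

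*Proof.* Let $K'$ be the barycentric subdivision of $K$. Let $f:M\to\mathbb R^m$ be affine on its simplices, with generic values at the vertices.

Since $m\le n-1$, the map $f$ has rank $m$ on every $(n-1)$-simplex. So the oriented fibres $\Pi(y)=f^{-1}(y)$ vary flat-continuously within each $n$-simplex. They are cycles for almost every $y$, and hence for every $y$. They vanish for large $y$. In a small cube inside a simplex they form a family of parallel planes, so $\Pi^*\lambda$ is a generator.

Write the barycentric coordinates of $K'$ as $(a,b)$. Here $a$ collects the coordinates of the barycentres of simplices of dimension at most $k$, and $b$ collects the rest. Let $h$ be the sum of the entries of $a$. Then $\{h=1\}$ is the $k$-skeleton of $K$, and $\{h=0\}$ has dimension $m-1$. For $\epsilon\in(0,1)$ define
$$\Psi(a,b)=\begin{cases}\left(\dfrac a\epsilon,\ \dfrac{1-h/\epsilon}{1-h}\,b\right),&h\le\epsilon,\\[2mm](a/h,\ 0),&h\ge\epsilon.\end{cases}$$
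This Lipschitz map preserves every simplex of $K'$ and is linearly homotopic to the identity. Put $\varphi(y)=\Psi_\#\Pi(y)$. Then $\varphi^*\lambda=\Pi^*\lambda$.

On each $n$-simplex $s$ of $K'$, the map $\Psi$ is given on two pieces by rational functions of bounded degree. Apply Bézout's bound and the area formula to the projections onto coordinate $k$-planes. This gives
$$\mathbf M\big(\Psi_\#(\Pi(y)\llcorner s)\big)\le Cr^k,\tag{9}$$
independently of $\epsilon$.

Call $s$ *bad* for $y$ if $y\in f(s\cap\{h\le\epsilon\})$. For $m+1$ pairwise disjoint $n$-simplices, the sets $f(s\cap\{h=0\})$ lie in $m+1$ generic affine hyperplanes of $\mathbb R^m$. They therefore have no common point. By compactness, if $\epsilon$ is small, no $y$ has $m+1$ pairwise disjoint bad simplices. Since degrees are bounded, each $y$ has at most $C$ bad simplices.

Outside the bad simplices, $\varphi(y)$ is supported in the $k$-skeleton of $K$. By the constancy theorem, it has constant multiplicity on each $k$-simplex of $K$ disjoint from the bad simplices. The rest of $\varphi(y)$ comes from at most $C$ simplices of $K'$. By (9), it has mass at most $Cr^k$. ∎

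The next lemma replaces cancellation mod 2. It removes the simplicial part of a cycle, however large its multiplicities are.

**Lemma 12.** *There is a continuous self-map $\Lambda$ of the space of null-homologous integral $k$-cycles, homotopic to the identity, such that for every such cycle $T$ and every simplicial $k$-chain $c$ of $K$,*
$$\mathbf M(\Lambda T)\le C\,\mathbf M(T-c)+C\operatorname{Vol}(M)r^{k-n}.$$

*Proof.* Let $w_\tau$ be the Whitney form of an oriented simplex $\tau$ [Wh]. The formula
$$\mathsf WT=\sum_\tau T(w_\tau)\,\tau$$
defines a flat-continuous chain map into real simplicial chains, and it fixes simplicial chains. For a $k$-simplex $\tau$, the form $w_\tau$ is supported in the star of $\tau$ and has norm at most $Cr^{-k}$. Hence $\mathbf M(\mathsf WS)\le C\mathbf M(S)$ for every $k$-chain $S$. Applying this to $S=T-c$ gives
$$\mathbf M(T-\mathsf WT)\le C\,\mathbf M(T-c).\tag{10}$$

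If $T$ bounds, then $\mathsf WT$ is a real simplicial boundary. Fix a linear right inverse of $\partial$ on the space of such boundaries. It gives
$$\mathsf WT=\sum_\sigma h_\sigma(T)\,\partial\sigma,$$
where $\sigma$ runs over the $(k+1)$-simplices and each $h_\sigma(T)\in\mathbb R$ is continuous in $T$.

For $s\in[0,1]$, let $\sigma_s\subset\sigma$ be the image of $\sigma$ under the homothety of ratio $s$ about its barycentre. For real $t$, define the integral chain
$$\sigma[t]=\lfloor t\rfloor\,\sigma+\sigma_{t-\lfloor t\rfloor}.$$
It depends continuously on $t$, including at the integers, and $\sigma[0]=0$. Moreover,
$$\mathbf M(\partial\sigma[t]-t\,\partial\sigma)\le Cr^k\quad\text{for all }t\in\mathbb R.\tag{11}$$

Set
$$\Lambda T=T-\sum_\sigma\partial\sigma[h_\sigma(T)].$$
Replacing $h_\sigma$ by $th_\sigma$, for $t\in[0,1]$, gives a homotopy to the identity. The mass bound follows from (10), (11) and the bound on the number of simplices. ∎

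*Proof of the upper bound.* By the Dold–Thom theorem, the infinite symmetric product $SP^\infty(S^m)$ is a $K(\mathbb Z,m)$. Extend $\varphi$ to it additively. Restriction to $S^m$ is an isomorphism on $H^m$, so the pullback of $\lambda$ is a fundamental class. Thus $u$ is induced by some map $X\to SP^\infty(S^m)$.

The spaces $SP^j(S^m)$ are simply connected, and the quotient $SP^j(S^m)/SP^{j-1}(S^m)$ is $(2j+m-3)$-connected [KK]. Hence the pair $(SP^\infty,SP^d)$ is $d$-connected, and we may take the map to land in $SP^d(S^m)$.

We obtain a family $F_0$ with $F_0^*\lambda=u$, each of whose members is a sum of $d$ cycles $\varphi(y_i)$. These cycles are null-homologous, because $\varphi(\infty)=0$ and $S^m$ is connected.

By Lemmas 11 and 12, the family $F=\Lambda\circ F_0$ satisfies $F^*\lambda=u$ and
$$\mathbf M(F(x))\le Cdr^k+C\operatorname{Vol}(M)r^{k-n}.$$
Taking $r=(\operatorname{Vol}(M)/d)^{1/n}$ proves the first assertion of Theorem 2.

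For $m\ge2$, every power of the fundamental class of $K(\mathbb Z,m)$ is nonzero. Indeed, by Serre's computation its reduction mod 2 is a polynomial generator. Apply the first assertion to the finite $mp$-skeleton of $K(\mathbb Z,m)$, with $d=mp$. This gives the upper bound for $\mathbb V_p(M)$. ∎

## 8. The lower bound and Theorem 3

This section follows the Lusternik–Schnirelmann arguments of [Gr, Gu, LMN]. Put $I=[0,1]^n$.

*Positivity.* By [GL, Theorem 2.3], an $m$-dimensional family in $\mathcal Z_k(I)$ of bounded mass and sufficiently small flat norm is null-homotopic.

If $\sup_Y\mathbf M(F)$ is small, then $F$ has small flat norm on a polyhedral neighbourhood of $Y$. So $F^*\lambda$ vanishes on the $m$-skeleton of that neighbourhood, and hence on the neighbourhood itself. Thus $\omega_1(I)>0$. Together with §7, this shows that
$$a:=\sup_q q^{-m/n}\omega_q(I)\in(0,\infty).$$

*Superadditivity.* Suppose the Lipschitz domains $U_i\subset M$ have disjoint interiors, and the positive integers $p_i$ satisfy $\sum p_i\le p$. Then
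$$\omega_p(M)\ge\sum_i\omega_{p_i}(U_i).\tag{12}$$

Otherwise there are a competitor $(F,Y)$ for $\omega_p(M)$ and numbers $c_i<\omega_{p_i}(U_i)$ with $\sup_Y\mathbf M(F)<\sum c_i$. The closed sets
$$Y_i=\{x\in Y:\|F(x)\|(\operatorname{int}U_i)\le c_i\}$$
cover $Y$. By the definition of $\omega_{p_i}(U_i)$, the class $(F^*\lambda)^{p_i}$ vanishes on an open neighbourhood of $Y_i$. The relative cup product shows that $(F^*\lambda)^p$ vanishes on the union of these neighbourhoods. This is a contradiction.

*Lower bound.* Fix $q$ and $\eta>0$, and put $J=\lfloor p/q\rfloor$. For large $p$, the manifold $M$ contains $J$ disjoint domains, each $(1+\eta)$-bilipschitz to a cube of volume $(1-\eta)\operatorname{Vol}(M)/J$. By (12) and scaling,
$$\omega_p(M)\ge J(1+\eta)^{-k}\left(\frac{(1-\eta)\operatorname{Vol}(M)}J\right)^{k/n}\omega_q(I).$$
Let $p\to\infty$, then let $\eta\to0$, and take the supremum over $q$. We obtain
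$$\liminf_{p\to\infty}p^{-m/n}\omega_p(M)\ge a\operatorname{Vol}(M)^{k/n}.\tag{13}$$
This completes the proof of Theorem 2. By the definition of $a$, it also proves Theorem 3 for cubes.

*General domains.* Place $U$ inside a cube $Q$. Choose finitely many cubes $Q_i\subset Q\setminus U$ with disjoint interiors, covering all but volume $\eta$ of $Q\setminus U$. Put $t=p/\operatorname{Vol}(U)$. By (12) and the result for cubes,
$$\omega_p(U)\le\omega_{\lceil t\operatorname{Vol}Q\rceil}(Q)-\sum_i\omega_{\lfloor t\operatorname{Vol}Q_i\rfloor}(Q_i)\le a\,t^{m/n}\big(\operatorname{Vol}(U)+\eta+o(1)\big).$$
Let $p\to\infty$ and then $\eta\to0$. Together with (13), this proves Theorem 3. ∎
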